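\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CE}{\mathcal{E}}

\begin{document}

\title{KPZ growth is subdiffusive in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the solution to the KPZ equation, in any dimension and for any strength
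of a noise that is white in time and smooth in space, has variance $O(t^{1-c})$ for
some $c>0$. The same bound holds for directed polymers, for last passage percolation,
and for first passage percolation on the cubic lattice along a coordinate axis, for a
class of weights that contains the exponential and uniform distributions. The best
general bound for these lattice models was the estimate $t/\log t$ of
Benjamini, Kalai and Schramm and its extensions.

The argument uses no exact formula, no invariant measure and no assumption on the
limit shape. If the bound fails, a convexity property of fractional moments produces a
passage time that is asymptotically Gaussian and whose mean is optimal. We show that
such a passage time cannot exist, since one could improve on it by switching between
two of its translates.
\end{abstract}

\tableofcontents

\section{Introduction}

This article concerns the fluctuations of the KPZ equation at large times, in arbitrary
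dimension $d\ge1$ and with all parameters held fixed. We write the equation as
\begin{equation}\label{e:KPZ}
\partial_t h=\tfrac12\Delta h+\tfrac12|\nabla h|^2-\tfrac12R(0)+\xi\;,\qquad h(0,\cdot)=0\;,
\end{equation}
where $x\in\R^d$ and $\xi$ is a centred Gaussian field with
\[
\E\,\xi(t,x)\xi(s,y)=\delta(t-s)R(x-y)\;,\qquad R(x)=\int\varrho(x+y)\varrho(y)\,dy\;.
\]
The function $\varrho\ge0$ is smooth and compactly supported, and its size is arbitrary.
The solution is $h=\log Z$, where $Z$ solves the It\^o equation
$\partial_tZ=\frac12\Delta Z+Z\xi$.

Kardar, Parisi and Zhang \cite{KPZ86} predicted that $h(t,0)$ fluctuates on a scale
$t^\chi$. The exponent $\chi$ should be shared by a large class of growth models, should
equal $\frac13$ when $d=1$, and should be smaller in higher dimensions. For space-time white
noise and $d=1$, Hairer \cite{Hai13} built a solution theory that is stable under
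approximation, with a view to proving that other systems are governed by the same
equation. This programme has been very successful for models in which a parameter is sent
to zero, see for example \cite{HQ18}. It does not address the behaviour of a fixed model
as $t\to\infty$. In that regime, the value $\frac13$ has been established for
one-dimensional models with special algebraic structure \cite{Joh00,BQS11,ACQ11,Sep12}.
For a general model, even the inequality $\chi<\frac12$ has been out of reach. It expresses that
the height fluctuates polynomially less than a sum of independent contributions.

The question has been studied most closely for first passage percolation. Kesten
\cite{Kes93} showed that the passage time over distance $n$ has variance $O(n)$. Benjamini,
Kalai and Schramm \cite{BKS03} improved this to $O(n/\log n)$ for two-point weights.
Their bound was extended to general weights in \cite{BR08,DHS15}, and to directed models
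in \cite{Cha14,Gra12,AZ13}. All of these works rest on hypercontractivity, which yields
a logarithm and no more. We refer to \cite{ADH17} for the history of the problem.
Outside the solvable and the weak disorder settings, the only polynomial improvement known to us is due to Basu,
Sidoravicius and Sly \cite{BSS}. It concerns planar Riemannian models, and their rotational
invariance is used in an essential way.

Our first result is the following.

\begin{theorem}\label{theo:KPZ}
For every $d\ge1$ and every $\varrho$ as above, there are $f\in\R$ and $c,C>0$ such that the
solution to \eqref{e:KPZ} satisfies
\[
\E\,|h(t,0)-ft|^2\le Ct^{1-c}\;,\qquad t\ge1\;.
\]
\end{theorem}

The proof applies equally to the classical lattice models, for which nothing is known about
the curvature of the limit shape. We impose the following condition on their weights.

\begin{definition}
A random variable $\omega$ is \emph{admissible} if $\E e^{\theta\omega}<\infty$ for some
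$\theta>0$, and if $\omega$ has the law of $\psi(g)$, where $g$ is a standard Gaussian vector
and $\psi+\frac L2|\cdot|^2$ is convex for some $L\ge0$.
\end{definition}

Gaussian variables are admissible. So are exponential variables and their negatives, by taking
$\psi=\pm\frac12(g_1^2+g_2^2)$. So is every variable with a strictly positive Lipschitz density on a
compact interval, by taking for $\psi$ its quantile function composed with the Gaussian
distribution function. The class is stable under multiplication by positive constants.

Assign i.i.d.\ weights $\tau_e>0$ to the nearest-neighbour edges of $\Z^{1+d}$, and let
$T(p,q)$ be the infimum of the total weights of the paths from $p$ to $q$.

\begin{theorem}\label{theo:FPP}
Let $d\ge1$ and suppose that $-\tau_e$ is admissible. Then there are $\mu,c,C>0$ such that
\[
\E\,|T(0,ne_1)-\mu n|^2\le Cn^{1-c}\;,\qquad n\ge1\;.
\]
\end{theorem}

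Finally, let $\mathcal R\ne\{0\}$ be a finite non-empty subset of $\Z^d$ with
$\mathcal R=-\mathcal R$. A directed path is a sequence $\pi$ with increments in
$\mathcal R$. Given i.i.d.\ weights $\omega(i,x)$, set
\begin{equation}\label{e:polymer}
F_n=\log\sum_\pi\exp\sum_{i=1}^n\omega(i,\pi_i)\qquad\text{or}\qquad
F_n=\max_\pi\sum_{i=1}^n\omega(i,\pi_i)\;,
\end{equation}
where $\pi$ runs over the directed paths of length $n$ starting at $0$. These are the directed polymer
and last passage percolation respectively.

\begin{theorem}\label{theo:polymer}
If the weights are admissible, then in both cases there are $f\in\R$ and $c,C>0$ such that
$\E|F_n-fn|^2\le Cn^{1-c}$. For even $n$, the same holds if one imposes $\pi_n=0$.
\end{theorem}

\begin{remark}
These statements control the mean as well as the variance. For instance,
Theorem~\ref{theo:FPP} gives $\E T(0,ne_1)=\mu n+O(n^{(1-c)/2})$, to be compared with the error
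$O(n^{1/2}\log n)$ in \cite{Ale97}. With exponential weights, the model is a time change of Eden's growth
model.
\end{remark}

\begin{remark}
We do not obtain the value of $\chi$, and we make no claim about the size of $c$. Weights
that take finitely many values are not covered. In Theorem~\ref{theo:FPP} we use the reflection symmetry
about the axis, so other directions are not covered either.
\end{remark}

Several of the tools that we use have been introduced by others.
\begin{itemize}
\item The convexity in $\theta$ of $\theta^{-1}\log\E e^{\theta F}$, for convex functions $F$ of a
Gaussian vector, is due to Chen \cite{Che23}; see \cite{PV18} for a closely related inequality. We need a
version for semiconvex $F$.
\item Bounding a fractional moment by coarse graining is a standard device for directed
polymers \cite{CV06,Lac10}. Our cells are not boxes. They are sublevel sets of the mean
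passage cost, and we control their growth only through their cardinality. This is what replaces
curvature.
\item The principle that fluctuations force the mean to fall short of its limiting value appears in
\cite{ADH15}. The selection of a scale at which fluctuations grow regularly is in the spirit of
\cite{BSS}.
\end{itemize}

In Section~\ref{sec:ideas} we formulate an abstract theorem, explain why it should be true, and deduce
the three results above from it. Section~\ref{sec:core} contains its proof. Its assumptions are checked
for the lattice models in Section~\ref{sec: lattice} and for \eqref{e:KPZ} in Section~\ref{sec:KPZ}. The
appendix contains two general inequalities.

\subsection{Notation}

Constants $c,C>0$ depend only on the model and may change from line to line. We write
$\square=[0,1)^d$, $|S|$ for the cardinality of a set, and $p_t$ for the heat kernel associated
to $\frac12\Delta$. Sums over $y$ run over $\Z^d$. Times are integers, except when we
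refer explicitly to the continuous model. Given $L\ge0$, we set
\[
\hat a=\frac a{1-La}\;,\qquad\lambda_F(a)=\frac1{\hat a}\log\E e^{\hat aF}\;,\qquad\lambda_F(0)=\E F\;.
\]
We only use $a\in[0,a_0]$, where $a_0\le\frac12$ is small enough that $a\le\hat a\le2a$. We
decrease $a_0$ whenever this is convenient.

\section{Main results and ideas of proof}\label{sec:ideas}

\subsection{An abstract statement}

\begin{definition}
A \emph{passage model} is a family of random variables $W(m,x;n,y)\in[-\infty,\infty)$,
indexed by integers $m<n$ and by $x,y\in\Z^d$, with the following properties. We write
$W_t(y)=W(0,0;t,y)$.
\begin{itemize}
\item Its law is invariant under the translations of $\Z^{1+d}$, and the spatial translations are mixing.
Subfamilies belonging to time intervals with disjoint interiors are independent.
\item One has $W(l,x;n,z)\ge W(l,x;m,y)+W(m,y;n,z)$.
\item The variables $W_t(y)$ and $W_t(-y)$ have the same law. They are either integrable or almost surely equal to
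$-\infty$. There is $r\ne0$ for which $W_1(r)$ is integrable.
\item One has $\sup_{t,y}t^{-1}\E W_t(y)=0$.
\end{itemize}
\end{definition}

The last property is a normalisation, which is obtained by subtracting a multiple $f(n-m)$ of the duration. Set
\[
\lambda_t(y,a)=\lambda_{W_t(y)}(a)\;,\qquad\Phi(a)=\sup_{t,y}\frac{\lambda_t(y,a)}t\;.
\]
We measure the distance of a pair $(t,y)$ from optimality by the non-negative \emph{deficits}
\[
D_t(y,a)=t\Phi(a)-\lambda_t(y,a)\;,\qquad D_t(y)=D_t(y,0)=-\E W_t(y)\;.
\]
The number of displacements with a deficit of order $1/a$ is measured by
\[
N(t,a)=\log\sum_ye^{-aD_t(y)}\;.
\]

\begin{assumption}[Convexity]\label{ass:convex}
For some $L\ge0$ and $a_0>0$, one has $\Phi(a_0)<\infty$, and $\lambda_t(y,\cdot)$ is convex on
$[0,a_0]$ whenever $W_t(y)$ is integrable.
\end{assumption}

\begin{assumption}[Volume]\label{ass:volume}
For $t\ge1$ and $0<a\le a_0$, one has $N(t,a)\le C\log(t/a)$.
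\end{assumption}

\begin{assumption}[Coarse graining]\label{ass:coarse}
For $0<a\le a_0$ and $2\le2s<t\le a^{-3}$, one has
\[
\log\sum_ye^{-aD_t(y,a)}\ge N(s,8a)-C\bigl(1+sa\Phi(a)\bigr)\;.
\]
\end{assumption}

The last assumption says that two passage times can only be positively correlated if the corresponding paths
can exchange their endpoints at little cost. Given $t$, $y$ and $b\in\Z^d$, write
\begin{equation}\label{e:Delta}
W=W_t(y)\;,\quad W^b=W(0,b;t,y+b)\;,\quad\Delta=W+W^b-W(0,0;t,y+b)-W(0,b;t,y)\;.
\end{equation}

\begin{assumption}[Crossing]\label{ass:cross}
For all large $t$, all $y$ with $D_t(y)\le t^{2/3}$ and all $b$, there is an event $\CE$ such that
\[
\E\bigl[e^{\hat a(W+W^b)}\,;\,\CE\cap\{\Delta>t^{2/5}\}\bigr]\le\exp\bigl(\hat a(2t\Phi(a)+t^{2/5})\bigr)\;,
\qquad0<a\le a_0\;.
\]
Furthermore, $\P(\CE)\to1$ as $t\to\infty$, uniformly in $y$ and $b$.
\end{assumption}

\begin{theorem}\label{theo:main}
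For every passage model satisfying Assumptions~\ref{ass:convex}--\ref{ass:cross}, there is $c\in(0,1]$
such that $\Phi(a)\le Ca^{1+c}$ on $[0,a_0]$.
\end{theorem}

The idea of the proof is as follows. Since $\Phi$ is convex and $\Phi(0)=0$, the function
\[
v(a)=\Phi(a)/a
\]
is non-decreasing. One should think of $2v(a)$ as the variance produced per unit time on those time
scales for which the fluctuations are of size $1/a$. If $v$ does not decay polynomially, then it is almost
constant over long ranges of scales. Over such a range, a convex function $\lambda_t(y,\cdot)$ that
nearly touches $t\Phi$ at one point must be nearly linear and nearly vanish at the origin. In other words, $W_t(y)$
is nearly a \emph{centred} Gaussian.

The difficulty is to find a pair $(t,y)$ for which the two functions nearly touch. A union bound over $y$
loses $\log t$, and we can only afford a constant. Assumption~\ref{ass:coarse} shows that the loss is
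in fact bounded by the \emph{increment} of $N$ over the range of scales in question. Since the total growth of $N$
is logarithmic, most of these increments are bounded.

It remains to rule out a centred Gaussian passage time. We translate it in space until it is partially, but not
completely, decorrelated from itself. The two paths then cross with positive probability. Between two
crossings one can follow whichever of them is better, and this produces a passage time with a strictly positive mean,
which the normalisation forbids.

We record two consequences of convexity. The inequality
$2\lambda_t(y,a)\le\lambda_t(y,0)+t\Phi(2a)$ can be written as
\begin{equation}\label{e:half}
D_t(y,a)\ge\tfrac12D_t(y)-ta\bigl(v(2a)-v(a)\bigr)\;.
\end{equation}
Combining it with Assumption~\ref{ass:coarse}, we obtain, for $2a\le a_0$ and $2s<t\le a^{-3}$,
\begin{equation}\label{e:step}
N(t,a/2)\ge N(s,8a)-C\bigl(1+ta^2v(2a)\bigr)\;.
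\end{equation}
Note also that $N(1,8a)\ge-8aD_1(r)\ge-C$.

\begin{corollary}\label{cor:main}
Let $c$ be as in Theorem~\ref{theo:main}. If $t$ is large and $t\le a^{-2-c}\le10t$, then
\begin{equation}\label{e:cor}
\sum_y\E e^{\hat aW_t(y)}\le t^C\;,\qquad\min_yD_t(y)\le Ca^{-1}\log t\;.
\end{equation}
The second bound also holds for $D_t(0)$ if $t$ is even or if $W_1(0)$ is integrable.
\end{corollary}

\begin{proof}
We have $ta^2v(2a)\le C$. Hence $\hat a\lambda_t(y,a)\le C-\frac a2D_t(y)$ by \eqref{e:half}, and the
first bound follows from Assumption~\ref{ass:volume}. By \eqref{e:step} with $s=1$,
\[
-C\le N(t,a/2)\le-\tfrac a4\min_yD_t(y)+N(t,a/4)\;,
\]
which gives the second. Finally, $D_{2t}(0)\le D_t(y)+D_t(-y)=2D_t(y)$ and
$D_{t+1}(0)\le D_t(0)+D_1(0)$.
\end{proof}

\subsection{Deduction of the results of the introduction}

Each of the three models gives rise to a passage model $W=w-f(n-m)$, where
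$f=\sup_{t,y}t^{-1}\E w(0,0;t,y)$ and $w$ is defined as follows.

For the directed models, $w(m,x;n,y)$ is given by \eqref{e:polymer}, using the paths from $(m,x)$ to
$(n,y)$ and the weights at times $m<i\le n$.

For first passage percolation, we call the first coordinate the \emph{level}. The \emph{slab} from $m$ to $n$
consists of the edges whose endpoints have levels in $[m,n]$, except for those lying within level $m$.
Then $-w(m,x;n,y)$ is the passage time from $(m,x)$ to $(n,y)$ inside this slab.

For the KPZ equation, let $Z(m,x;n,y)$ be the fundamental solution to the equation for $Z$, and set
\begin{equation}\label{e:defw}
w(m,x;n,y)=\int_\square\int_\square\log Z(m,x+u;n,y+u')\,du\,du'\;.
\end{equation}

\begin{proposition}\label{prop:verify}
In all cases, $W$ is a passage model satisfying Assumptions~\ref{ass:convex}--\ref{ass:cross}.
\end{proposition}

This is proved in Sections~\ref{sec: lattice} and~\ref{sec:KPZ}.

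\begin{proof}[Proof of Theorems~\ref{theo:KPZ}, \ref{theo:FPP} and~\ref{theo:polymer}]
Let $t$ be the time parameter, which we may assume to be large, and set $a=(2t)^{-1/(2+c)}$. Let $F$ be
$h(t,0)-ft$, $-T(0,te_1)-ft$ or $F_t-ft$, depending on the model. It is checked in
Sections~\ref{sec: lattice} and~\ref{sec:KPZ} that $\lambda_F$ is convex. We claim that
\begin{equation}\label{e:claim}
\E F\ge-Ca^{-1}\log t\;,\qquad\E e^{\hat aF}\le t^C\;.
\end{equation}
Given this, $|\E F|\le Ca^{-1}\log t$ by Jensen's inequality. By Fatou's lemma, the right derivative of
$\lambda_F$ at $0$ is at least $\frac12\Var F$. Convexity therefore yields
\[
\Var F\le2a^{-1}\bigl(\lambda_F(a)-\lambda_F(0)\bigr)\le Ca^{-2}\log t\;.
\]
Hence $\E F^2\le Ct^{2/(2+c)}\log^2t$, as required.

For the directed models, \eqref{e:claim} follows from Corollary~\ref{cor:main}, because
$\max_yW_t(y)\le F\le\log\sum_ye^{W_t(y)}$ and $\hat a\le1$. With the constraint $\pi_t=0$, one simply has $F=W_t(0)$.

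For first passage percolation, $F\ge W_t(0)$ gives the first bound. For the second, stop a geodesic when it first
reaches level $t$, and split it at its last previous visit to level $0$. The two pieces use disjoint sets of edges, and
the second one lies in the slab from $0$ to $t$. Lemma~\ref{lem:BK} gives
\[
\E e^{\hat aF}\le\sum_x\E e^{-\hat aT(0,(0,x))}\sum_y\E e^{\hat aW_t(y)}\;.
\]
The first sum is at most $Ca^{-d}$ by \eqref{e:Peierls} below and Jensen's inequality. The constant $\mu=-f$ is positive, also by
\eqref{e:Peierls}.

For the KPZ equation, $h(t,0)$ has the law of $\log\int Z(0,0;t,y)\,dy$. Let $n=\lfloor t\rfloor$.
Applying Jensen's inequality to the noise on $[n,t]$, we get $\E h(t,0)\ge\E h(n,0)-C$ and
$\E e^{ah(t,0)}\le\E e^{ah(n,0)}$. Next, $\E h(n,0)-fn\ge-D_n(0)$, by Jensen's inequality and
\eqref{e:mean} below. Finally, concavity, stationarity and Lemma~\ref{lem:extend} with $\ell=s=1$ yield
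\[
\E e^{a(h(n,0)-fn)}\le\sum_y\E\Bigl(e^{-fn}\int_\square\int_{y+\square}Z(0,x;n,x')\,dx'\,dx\Bigr)^a
\le C\sum_y\E e^{aW_{n+2}(y)}\;.
\]
Here $L=0$, so that $\hat a=a$, and \eqref{e:claim} follows again from Corollary~\ref{cor:main}.
\end{proof}

\section{Proof of the abstract theorem}\label{sec:core}

Theorem~\ref{theo:main} follows at once from the two propositions of this section.

\subsection{Construction of a Gaussian passage time}

\begin{proposition}\label{prop:Gauss}
Let Assumptions~\ref{ass:convex}--\ref{ass:coarse} hold, and suppose that the conclusion of
Theorem~\ref{theo:main} fails. Then there is a sequence of triples $(t,y,\sigma)$, with $t\to\infty$ and
$t^{9/20}\le\sigma\le C\sqrt t$, along which $X=W_t(y)/\sigma$ satisfies
\begin{equation}\label{e:Gauss}
\E X\to0\;,\qquad\E e^{xX}\to e^{x^2/2}\quad\text{for every }x>0\;.
\end{equation}
Furthermore, $t\Phi(a')\le\sigma/2$, where $a'$ is defined by $\hat a'=1/\sigma$.
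\end{proposition}

\begin{proof}
Set $a_k=16^{-k}$ for large $k$. Fix an integer $M\ge2$ and let $\eps=10^{-4M}$. Since $v$ is monotone and does not decay
polynomially, there are arbitrarily large $n$ with $v(a_{2n})\ge e^{-\eps n}$. We take such an $n$, large in terms of
$M$. The constants below depend on neither $M$ nor $n$. For $n\le k\le2n$, define
\[
t_k=\Bigl\lceil\frac1{a_k^2v(4a_k)}\Bigr\rceil\;,\qquad N_k=N(t_k,a_k)\;.
\]
Then $c\,256^k\le t_k\le2e^{\eps n}256^k$ and $t_{k+1}>2t_k$.

\smallskip\noindent\textbf{1. Choice of a range of scales.}
Apply \eqref{e:step} with $a=2a_{k+1}$, $t=t_{k+1}$ and $s=t_k$. Since $ta^2v(2a)\le8$, we obtain
\[
N_{k+1}\ge N_k-C\;.
\]
Taking $s=1$ instead shows in the same way that $N_n\ge-C$. By Assumption~\ref{ass:volume}, $N_k\le Cn$ for all $k\le2n$.

Consider the values $k=n+jM$ with $0\le j<\lfloor n/M\rfloor$. The numbers $N_{k+M}-N_k+CM$ are
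non-negative, and their sum is $O(n)$. The numbers $\log(v(a_k)/v(a_{k+M}))$ are non-negative, and their sum is at most
$2\eps n$. By Markov's inequality, one of these values of $k$ satisfies both
\begin{equation}\label{e:good}
N_{k+M}\le N_k+CM\qquad\text{and}\qquad v(a_k)\le e^{10\eps M}v(a_{k+M})\;.
\end{equation}
For this $k$, we set
\[
s=t_k\;,\qquad t=t_{k+M}\;,\qquad a=a_k/8\;,\qquad\sigma^2=2tv(a)\;.
\]
By \eqref{e:good}, we have $2\le\sigma^2a_{k+M}^2\le8$. Thus $\sigma a$ is comparable to $16^M$, and our choice of
$\eps$ ensures that
\begin{equation}\label{e:flat}
ta^2\bigl(v(2a)-v(a)\bigr)\le\tfrac12\sigma^2a^2\bigl(e^{10\eps M}-1\bigr)\le1\;.
\end{equation}
The bounds $t^{9/20}\le\sigma\le C\sqrt t$ follow from $e^{-\eps n}\le v(a)\le C$.

\smallskip\noindent\textbf{2. Choice of the displacement.}
We have $t\le a^{-3}$ because $n$ is large, and $sa\Phi(a)\le2$. Assumption~\ref{ass:coarse} and \eqref{e:good} give
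\[
\sum_ye^{-aD_t(y,a)}\ge e^{N_k-C}\ge e^{-CM}\sum_ye^{-a_{k+M}D_t(y)}\;.
\]
Since $a_{k+M}\le a/4$, there is therefore a $y$ with $D_t(y)<\infty$ and $aD_t(y,a)\le\frac a4D_t(y)+CM$. On the other hand,
$aD_t(y,a)\ge\frac a2D_t(y)-1$ by \eqref{e:half} and \eqref{e:flat}. It follows that $D_t(y)\le CM/a$, and then that
\[
D_t(y,a)\le CM/a\;.
\]

\smallskip\noindent\textbf{3. Conclusion.}
Consider the convex function $\gamma(a')=\lambda_t(y,a')-\frac12\sigma^2a'$. For $a'\le a$, the monotonicity of $v$ gives
\begin{equation}\label{e:upper}
\lambda_t(y,a')\le t\Phi(a')\le\tfrac12\sigma^2a'\;,
\end{equation}
so that $\gamma\le0$ on $[0,a]$. We have just seen that $\gamma(a)\ge-CM/a$, while $\gamma(2a)\le2/a$ by \eqref{e:flat}.
For $a'\in[0,a]$, the point $a$ is a convex combination of $a'$ and $2a$ in which $a'$ has weight at least $\frac12$. Hence
\[
-CM16^{-M}\sigma\le-CM/a\le\gamma(a')\le0\;,\qquad0\le a'\le a\;.
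\]
Now let $M\to\infty$. Taking $a'=0$ shows that $\E X\to0$. For fixed $x>0$, define $a'$ by $\hat a'=x/\sigma$. Then $a'\le a$ for large $M$,
$\sigma a'\to x$, and
\[
\log\E e^{xX}=x\lambda_t(y,a')/\sigma\to x^2/2\;.
\]
The last claim follows from \eqref{e:upper} and $a'\le\hat a'$.
\end{proof}

\subsection{Switching between translates}

\begin{proposition}\label{prop:switch}
In a passage model satisfying Assumption~\ref{ass:cross}, there is no sequence with the properties listed in
Proposition~\ref{prop:Gauss}.
\end{proposition}

\begin{proof}
Suppose that there is one. We use the notation \eqref{e:Delta} and write $X^b=W^b/\sigma$. All limits are taken
along the sequence.

\smallskip\noindent\textbf{1. A unit translation has no effect.}
One can go from $(-1,r)$ to $(t+1,y+r)$ by way of $(0,0)$ and $(t,y)$, or by way of $(0,2r)$ and $(t,y+2r)$. The first and last steps
contribute integrable variables, whose laws do not depend on $t$. Therefore
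\[
0\ge\E W_{t+2}(y)\ge\E\max(W,W^{2r})-C=\E W+\tfrac12\E|W-W^{2r}|-C\;,
\]
so that $\E|X-X^{2r}|\to0$.

\smallskip\noindent\textbf{2. Choice of the translation.}
Let $\rho(b)=\|e^X-e^{X^b}\|_{L^2}$. Since $\E e^{4X}$ is bounded and
$|e^x-e^{x'}|\le(1\wedge|x-x'|)(e^x+e^{x'})$, we have
\begin{equation}\label{e:rho}
\rho(b)\le C\bigl(\E|X-X^b|\bigr)^{1/4}\;.
\end{equation}
By stationarity, $|\rho(b+2r)-\rho(b)|\le\rho(2r)\to0$. Moreover $\rho(0)=0$. By mixing,
$\lim_{j\to\infty}\rho(2jr)^2=2\Var(e^X)$, and this converges to $2(e^2-e)$ by \eqref{e:Gauss}. We can
therefore choose multiples $b$ of $2r$ with $\rho(b)^2\to e^2-e$. By \eqref{e:rho} and \eqref{e:Gauss}, they satisfy
\begin{equation}\label{e:partial}
\E|W-W^b|\ge c\sigma\;,\qquad\E e^{X+X^b}\to\tfrac12(e^2+e)>e\;.
\end{equation}

\smallskip\noindent\textbf{3. The paths cross.}
Since $D_t(y)=o(\sigma)$, we can apply Assumption~\ref{ass:cross} with $\hat a=1/\sigma$. As $t^{2/5}=o(\sigma)$, it gives
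\[
\E\bigl[e^{X+X^b}\,;\,\CE\cap\{\Delta>t^{2/5}\}\bigr]\le e+o(1)\;.
\]
The variable $e^{X+X^b}$ is bounded in $L^2$. By \eqref{e:partial} and the Cauchy--Schwarz inequality, the complementary event has
probability bounded away from $0$. Since $\P(\CE)\to1$, we conclude that
\begin{equation}\label{e:cross}
\P(\Delta\le t^{2/5})\ge c\;.
\end{equation}

\smallskip\noindent\textbf{4. Switching.}
Consider three consecutive blocks of duration $t$. For $i=1,2,3$, let $A_i$, $B_i$, $K_i$, $K_i'$ be the
translates by $(i-1)(t,y)$ of
\[
W\;,\qquad W^b\;,\qquad W(0,0;t,y+b)\;,\qquad W(0,b;t,y)
\]
respectively, and let $\Delta_i=A_i+B_i-K_i-K_i'$. Different blocks are independent. Set
\[
U=K_1+B_2+K_3'-\sum_iA_i\;,\qquad V=K_1'+A_2+K_3-\sum_iB_i\;.
\]
By superadditivity, $W(0,0;3t,3y)\ge\sum_iA_i+U_+$ and $W(0,b;3t,3y+b)\ge\sum_iB_i+V_+$. Both left hand sides have
non-positive means, so that
\begin{equation}\label{e:gain}
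\E(U_++V_+)\le6D_t(y)=o(\sigma)\;.
\end{equation}
Let $G$ be the event that $\Delta_1\le t^{2/5}$ and $\Delta_3\le t^{2/5}$. It does not involve the second block, and $\P(G)\ge c^2$ by
\eqref{e:cross}. On $G$ we have $U+V=-\Delta_1-\Delta_3\ge-2t^{2/5}$, and hence
\[
U_++V_+\ge|U|-2t^{2/5}\;.
\]
Conditionally on the first and third blocks, $U$ is the sum of a constant and of the centred variable $B_2-A_2$. Every centred $Y$ satisfies
$\E|Y+x|\ge\frac12\E|Y|$ for all $x\in\R$. Using \eqref{e:partial}, we obtain
\[
\E(U_++V_+)\ge\P(G)\bigl(\tfrac12\E|W-W^b|-2t^{2/5}\bigr)\ge c\sigma\;,
\]
which contradicts \eqref{e:gain}.
\end{proof}

\section{Treatment of the lattice models}\label{sec: lattice}

We begin with an observation that is used for all models. Suppose that, for some $t'$, one has
\begin{equation}\label{e:growth}
\E e^{\hat aW_{nt'}(y)}\le C\,\Xi^n\qquad\text{for all $n$ and $y$.}
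\end{equation}
Then
\begin{equation}\label{e:growth2}
\hat a\,t'\Phi(a)\le\log\Xi\;.
\end{equation}
Indeed, superadditivity and independence give $\lambda_{jt}(jy,a)\ge j\lambda_t(y,a)$. It suffices to take for $j$ a
large multiple of $t'$.

The cells used for coarse graining are provided by the following lemma.

\begin{lemma}\label{lem:cell}
Let Assumption~\ref{ass:volume} hold, let $a$ be small and let $s\le a^{-3}$. Then there is $j\ge1$ such that the set
$S=\{y:D_s(y)\le j/a\}$ is finite, non-empty and symmetric, and satisfies
\[
(1-2\hat a)\log|S|-2\hat aj/a\ge N(s,8a)-C\;.
\]
\end{lemma}

\begin{proof}
Write $S_j$ for this set. Since $e^{N(s,8a)}\le\sum_{j\ge1}|S_j|e^{-8(j-1)}$, there is $j$ with
$\log|S_j|\ge N(s,8a)+6j-C$. We also have $\log|S_j|\le j+N(s,a)\le j+C\log(1/a)$. Hence
$2\hat a\log|S_j|\le j+C$, while $2\hat aj/a\le4j$.
\end{proof}

\subsection{Directed polymers and last passage percolation}

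Let $g$ be the vector of all the Gaussian variables that generate the weights in a finite region. The weight of a path, plus
$\frac L2|g|^2$, is a convex function of $g$, since a path uses each site at most once. Convexity is preserved by taking maxima and
logarithms of sums of exponentials. Lemma~\ref{lem:convex} therefore applies to $w$ and to $F_n$.

For small $\theta$ we have
$\E e^{\theta w(0,0;t,y)}\le(|\mathcal R|\,\E e^{\theta\omega})^t$, so that $f$ and $\Phi(a_0)$ are finite. The properties of a passage
model are immediate, and Assumption~\ref{ass:convex} holds. So does Assumption~\ref{ass:volume}, because $D_t\ge0$ and at most $(Ct)^d$
sites are accessible at time $t$.

\begin{proof}[Verification of Assumption~\ref{ass:coarse}]
Let $S$ and $j$ be as in Lemma~\ref{lem:cell}, and let $t'=t-2s$. For $z\in\Z^d$, set
\[
H(z)=\max\{W(0,x;t',x'):x\in S,\ x'\in z+S\}\;.
\]
A maximising pair $(x,x')$ depends only on the weights between times $0$ and $t'$. Join $(-s,0)$ to $(0,x)$, and $(t',x')$ to $(t'+s,z)$.
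Since $S=-S$, each of these two connections has conditional mean at least $-j/a$. The conditional Jensen inequality gives
\begin{equation}\label{e:extend}
\E e^{\hat aH(z)}\le e^{2\hat aj/a}\,\E e^{\hat aW_t(z)}\;.
\end{equation}

Now fix $n$ and $y$. For both models,
\[
e^{W_{nt'}(y)}\le\Sigma:=\sum_{x_1,\dots,x_{n-1}}\prod_{i=1}^ne^{W((i-1)t',x_{i-1};it',x_i)}\;,\qquad x_0=0\;,\quad x_n=y\;.
\]
For every $i\in\{0,\dots,n\}$, mark each point of $\Z^d$ with probability $1/|S|$, independently of everything else. We say that $x_i$ is
\emph{covered} if $x_i\in z_i+S$ for a point $z_i$ marked at step $i$. This has probability at least $\frac12$.

Let $\Sigma'$ be the part of $\Sigma$ in which every $x_i$ is covered, and let $\E'$ be the expectation over the marks. Since $\Sigma'\le\Sigma$ and
$\hat a\le1$,
\[
\E'(\Sigma')^{\hat a}\ge\Sigma^{\hat a-1}\,\E'\Sigma'\ge2^{-n-1}\Sigma^{\hat a}\;.
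\]
On the other hand, $\Sigma'$ is at most a sum over marked sequences $(z_i)$ with $z_0\in S$. Each term is a product of $n$ independent
factors, the $i$th of which is distributed as $|S|^2e^{H(z_i-z_{i-1})}$. A given sequence is marked with probability $|S|^{-n-1}$.
By the subadditivity of $x\mapsto x^{\hat a}$, \eqref{e:growth} holds with
\begin{equation}\label{e:Xi}
\Xi=2|S|^{2\hat a-1}\sum_z\E e^{\hat aH(z)}\;.
\end{equation}
Finally, since $D_t(z,a)\ge0$ and $\hat a\ge a$,
\[
\sum_z\E e^{\hat aW_t(z)}\le e^{\hat at\Phi(a)}\sum_ze^{-aD_t(z,a)}\;.
\]
Inserting this and \eqref{e:extend} into \eqref{e:growth2}, we obtain
\[
\log\sum_ze^{-aD_t(z,a)}\ge(1-2\hat a)\log|S|-2\hat aj/a-2s\hat a\Phi(a)-C\;.
\]
Lemma~\ref{lem:cell} concludes the proof.
\end{proof}

\begin{proof}[Verification of Assumption~\ref{ass:cross}]
We take for $\CE$ the whole probability space, and we may assume that $b\ne0$. In last passage percolation, if the two maximising paths share a site, then
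exchanging their ends shows that $\Delta\le0$. On $\{\Delta>0\}$ they are therefore disjoint, and Lemma~\ref{lem:BK} bounds the expectation in question by
$(\E e^{\hat aW})^2\le e^{2\hat at\Phi(a)}$.

For the polymer, let $\nu(i,z)$ and $\nu^b(i,z)$ be the probabilities of visiting $(i,z)$ under the Gibbs measures associated with $W$ and $W^b$.
Exchanging the ends of the paths through $(i,z)$ shows that
\[
e^{-\Delta}\ge\nu(i,z)\,\nu^b(i,z)\;.
\]
If $\Delta>t^{2/5}$ and $t$ is large, the sets $A=\{\nu\ge t^{-d-2}\}$ and $A^b=\{\nu^b\ge t^{-d-2}\}$ are therefore disjoint.
Each polymer can reach at most $Ct^{d+1}$ sites, so it stays in its own set with probability at least $\frac12$. Hence $e^{W+W^b}$ is at most four times
the product of the two partition functions restricted to $A$ and to $A^b$. Lemma~\ref{lem:BK} now gives the bound $4^{\hat a}e^{2\hat at\Phi(a)}$.
\end{proof}

\subsection{First passage percolation}

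Since $\tau_e>0$, there is $\beta\ge1$ with $\E e^{-\beta\tau_e}\le1/(4d+4)$. Summing over self-avoiding paths gives
\begin{equation}\label{e:Peierls}
\E e^{-\beta T(0,p)}\le2^{1-|p|_1}\;,\qquad p\in\Z^{1+d}\;.
\end{equation}
In particular, geodesics exist, both in the whole lattice and in slabs. Admissibility implies that $\tau_e$ has moments of all orders.

Consecutive slabs are disjoint, so $W$ is a passage model. Lemma~\ref{lem:convex} applies to the negatives of passage times restricted to a finite box, by the same argument as
above, and its conclusion passes to the monotone limit. Since $w\le0$, Assumption~\ref{ass:convex} follows. By \eqref{e:Peierls} and Jensen's inequality,
$D_t(y)\ge c|y|_1-Ct$, which gives Assumption~\ref{ass:volume}. Assumption~\ref{ass:cross} is verified exactly as for last passage percolation.

\begin{proof}[Verification of Assumption~\ref{ass:coarse}]
The only new feature is that a geodesic can backtrack. Let $S$, $j$ and $t'$ be as before, and set $\ell=\lceil1/a\rceil$ and $\Lambda=\{0,\dots,\ell-1\}^d$.

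Take a geodesic for $W_{nt'}(y)$. Let $(it',x_i)$ be its first point at level $it'$. Let $(it',x_i')$ be its last point at that level before it reaches level $(i+1)t'$.
The piece from $(it',x_i')$ to $((i+1)t',x_{i+1})$ lies in the slab between these two levels. We call the piece from $(it',x_i)$ to $(it',x_i')$ a \emph{detour}. The $2n$ pieces with
$0\le i<n$ use disjoint sets of edges. Define $\zeta_i\in\ell\Z^d$ by $x_i'-x_i\in\zeta_i+\Lambda$, and set
\begin{align*}
H(z)&=\max\{W(0,x;t',x'):x\in S+\Lambda,\ x'\in z+S\}\;,\\
J(\zeta)&=\min\{T((0,x),(0,x+z)):x\in S,\ z\in\zeta+\Lambda\}\;.
\end{align*}

With the same random marks as before, all the $x_i$ are covered with probability at least $2^{-n-1}$. If $x_i\in z_i+S$ for every $i$, then the $i$th detour competes in a translate of
$J(\zeta_i)$, and the next piece competes in a translate of $H(z_{i+1}-z_i-\zeta_i)$. We sum over the marked sequences $(z_i)$ and over the $(\zeta_i)$, and apply Lemma~\ref{lem:BK} to the $2n$
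pieces. This gives \eqref{e:growth} with
\[
\Xi=\frac2{|S|}\sum_{\zeta\in\ell\Z^d}\E e^{-\hat aJ(\zeta)}\sum_z\E e^{\hat aH(z)}\;.
\]
By \eqref{e:Peierls}, a union bound and Jensen's inequality,
\[
\E e^{-\hat aJ(\zeta)}\le\bigl(|S|\,\ell^d\,2^{1+d\ell-|\zeta|_1}\bigr)^{\hat a/\beta}\;.
\]
Since $1\le\hat a\ell\le4$, the sum over $\zeta$ is at most $C|S|^{\hat a}$.

A slab contains the edges within its top level. Hence $D_s(x)\le j/a+d\ell\,\E\tau_e$ for $x\in S+\Lambda$, and \eqref{e:extend} remains true up to a constant factor. We have thus recovered
\eqref{e:extend} and \eqref{e:Xi} up to constants, and the proof ends as before.
\end{proof}

\section{Treatment of the KPZ equation}\label{sec:KPZ}

In this section $L=0$. We use the Feynman--Kac formula \cite{BC95}
\[
Z(u,x;s,x')=p_{s-u}(x'-x)\,e^{G(u,x;s,x')}\;,\qquad
e^{G}=\mathbf B\Bigl[\exp\Bigl(\int_u^s\xi(q,X_q)\,dq-\tfrac12R(0)(s-u)\Bigr)\Bigr]\;,
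\]
where $\mathbf B$ is the law of the Brownian bridge $X$ from $(u,x)$ to $(s,x')$. For every deterministic continuous path $\gamma$, the field $\xi(q,\cdot+\gamma_q)$ has the same law as $\xi$. Consequently, the law of
$G$ depends only on $s-u$, and the same is true of its gradients in the endpoints. We write $g_{s-u}=\E G$. We have $\E e^G=1$, and $-\frac12R(0)s\le g_s\le0$ by Jensen's inequality.

Write $\xi$ as the spatial convolution of $\varrho$ with white noise, and expand the latter in an orthonormal basis. The conditional expectation of $e^G$ given finitely many coordinates is a mixture of exponentials of
affine functions, whose gradients have norm at most $\sqrt{R(0)(s-u)}$. Its logarithm is therefore convex and Lipschitz with this constant. Passing to the limit, we see that $G$ has Gaussian concentration on the scale
$\sqrt{s-u}$, and that the conclusion of Lemma~\ref{lem:convex} holds for $w$ and for $h(t,0)$.

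The family \eqref{e:defw} is superadditive by the semigroup property and Jensen's inequality, and it satisfies $\E e^w\le1$. So $W$ is a passage model satisfying Assumption~\ref{ass:convex}. Moreover,
\begin{equation}\label{e:mean}
D_t(y)=D_t(0)+\frac{|y|^2}{2t}\;,\qquad D_t(0)=ft-g_t+\frac d2\log(2\pi t)+\frac d{12t}\;,
\end{equation}
which implies Assumption~\ref{ass:volume}.

\subsection{Coarse graining}

For an integer $\ell\ge1$, consider the cubes $Q_z=\ell(z+\square)$, and set
\[
\mathcal Z_{t'}(z)=e^{-ft'}\int_{Q_0}\int_{Q_z}Z(0,x;t',x')\,dx'\,dx\;.
\]

\begin{lemma}\label{lem:extend}
For all $s,t'\ge1$, $a\le1$ and $y\in Q_z\cap\Z^d$,
\[
\E\,\mathcal Z_{t'}(z)^a\le\exp\bigl(2aD_s(0)+Ca\ell^2/s\bigr)\,\E e^{aW_{t'+2s}(y)}\;.
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the probability measure on $Q_0\times Q_z$ with density proportional to $Z(0,x;t',x')$. By the semigroup property and Jensen's inequality, $W(-s,0;t'+s,y)-\log\mathcal Z_{t'}(z)$ is at least the average of
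\[
\log Z(-s,u;0,x)+\log Z(t',x';t'+s,y+u')-2fs
\]
over $(x,x')\sim\nu$ and $u,u'\in\square$. Conditionally on the noise on $[0,t']$, this average has mean at least $-2D_s(0)-C\ell^2/s$, by \eqref{e:mean}. The conditional Jensen inequality concludes the proof.
\end{proof}

\begin{proof}[Verification of Assumption~\ref{ass:coarse}]
Set $t'=t-2s$ and $\ell=\lceil\sqrt{s/a}\,\rceil$. Divide $[0,n(t'+1)]$ into $n$ blocks of length $t'$, each followed by a layer of length $1$. We bound $e^{W_{n(t'+1)}(y)}$ by the corresponding integral of $Z$ over two unit cubes.

By concavity, averaging this integral over the noise in the layers can only increase its $a$th moment. It replaces the propagator of each layer by $p_1$. For $x\in Q_z$ and $x'\in Q_{z'}$, we have
\[
p_1(x-x')\le\kappa(z-z')\;,\qquad\kappa(z)=\exp\bigl(-\tfrac12\operatorname{dist}(Q_0,Q_z)^2\bigr)\;,
\]
and $\sum_z\kappa(z)^a\le C$ because $a\ell^2\ge1$. We decompose according to the cubes visited at the two ends of each block, and use the subadditivity of $x\mapsto x^a$ and the independence of the blocks. This gives \eqref{e:growth}, with
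$t'+1$ in place of $t'$, for
\[
\Xi=C\sum_z\E\,\mathcal Z_{t'}(z)^a\le Ce^{2aD_s(0)}\ell^{-d}\sum_y\E e^{aW_t(y)}\;.
\]
Here we averaged Lemma~\ref{lem:extend} over the $\ell^d$ integer points of each cube. By \eqref{e:growth2},
\[
\log\sum_ye^{-aD_t(y,a)}\ge d\log\ell-2aD_s(0)-2sa\Phi(a)-C\;.
\]
It remains to note that $N(s,8a)\le d\log\ell-8aD_s(0)+C$ by \eqref{e:mean}.
\end{proof}

\subsection{Crossing}

Two continuous paths interact as soon as they come close to each other. To turn such an encounter into a crossing, we need to be able to move a path by a distance of order $1$.

\begin{lemma}\label{lem:osc}
For every $k\ge1$ there is $C_k$ such that, for real $s\ge1$, the gradient of $G(0,\cdot\,;s,\cdot)$ at any point has $L^k$ norm at most $C_ks^{1/4}$. The same holds for the oscillation of this function over a product of two balls of fixed radius.
\end{lemma}

\begin{proof}
The second claim follows from the first by Morrey's inequality. By time reversal and the invariance noted above, it suffices to consider the derivative in the final point, in the direction of a unit vector $e$, with both endpoints at $0$.
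Write $\langle\cdot\rangle$ for the corresponding Gibbs average over bridges. Shifting the path by a multiple of $(q-s+1)_+\,e$ and using the Cameron--Martin formula, we get
\[
\partial_eG=\langle e\cdot X_{s-1}\rangle+\langle Y\rangle\;,\qquad Y=\int_{s-1}^s(q-s+1)\,\partial_e\xi(q,X_q)\,dq\;.
\]

Tilting the bridge by $\exp(\eta\,e\cdot X_{s-1})$ amounts to shifting it by a deterministic path. Since $e\cdot X_{s-1}$ has variance at most $1$ under $\mathbf B$, we obtain
\[
\eta\,\langle e\cdot X_{s-1}\rangle\le\log\langle e^{\eta\,e\cdot X_{s-1}}\rangle\le\tfrac12\eta^2+G^\eta-G\;,
\]
where $G^\eta$ has the same law as $G$. By Gaussian concentration, $\|G^\eta-G\|_{L^k}\le C_k\sqrt s$. Taking $\eta=\pm s^{1/4}$ bounds the first term.

For the second term, let $\nu$ be the Gibbs measure built from the noise before time $s-1$ only, and let $I=\int_{s-1}^s\xi(q,X_q)\,dq$. By Jensen's inequality,
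\[
\pm\langle Y\rangle\le\log\frac{\nu(e^{I\pm Y})}{\nu(e^I)}\le\log\nu(e^{I\pm Y})-\nu(I)\;.
\]
Conditionally on $\nu$, the variable $\nu(I)$ is a centred Gaussian with variance at most $R(0)$, and $\nu(e^{I\pm Y})$ has bounded mean. So $\langle Y\rangle$ has exponential tails, uniformly in $s$.
\end{proof}

\begin{proof}[Verification of Assumption~\ref{ass:cross}]
By \eqref{e:mean}, we have $|y|\le t$ once $t$ is large. Let $r_0$ be such that $R$ vanishes outside of the ball of radius $r_0$, and let $r_1=r_0+2+\sqrt d$. Write $\nu$ and $\nu^b$ for the Gibbs measures on the paths from
$(0,0)$ to $(t,y)$ and from $(0,b)$ to $(t,y+b)$. We call the elements of $t^{-2}\Z\cap(0,t)$ \emph{grid times}. A path is \emph{regular} if it stays within distance $t^{11/10}$ of its starting point, and moves by at most $1$ during every time interval
of length $t^{-2}$. Let $\CE$ be the event on which the following three statements hold.
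\begin{enumerate}
\item Under each of $\nu$ and $\nu^b$, the path is regular with probability at least $\frac78$.
\item For every grid time $s\ge t/2$ and $x_0\in\{0,b\}$, the function $\log Z(0,x_0;s,\cdot)$ oscillates by at most $t^{1/3}$ on each ball $B(z,r_1)$ with $z\in\Z^d$ and $|z-x_0|\le3t^{11/10}$. The same is true of
$\log Z(s,\cdot\,;t,x_0)$, for grid times $s\le t/2$ and $x_0\in\{y,y+b\}$.
\item The function $\log Z(0,\cdot\,;t,\cdot)$ oscillates by at most $t^{1/3}$ on $(x_0+\square)\times(x_1+\square)$, for those $x_0\in\{0,b\}$ and $x_1\in\{y,y+b\}$ that satisfy $|x_0-x_1|\le10t^{11/10}$.
\end{enumerate}
A bridge is irregular with probability at most $C\exp(-ct^{6/5})$, while $G\ge-Ct$ with probability tending to $1$. By Markov's inequality, the first statement holds with probability tending to $1$. So do the other two, by Lemma~\ref{lem:osc}
with large $k$ and a union bound over polynomially many balls. Here, the heat kernel contributes only $O(t^{1/10})$ to the oscillations. All of these estimates are uniform in $y$ and $b$.

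Say that two paths are \emph{apart} if their distance exceeds $r_0$ at all times. We claim that, for large $t$,
\begin{equation}\label{e:apart}
(\nu\otimes\nu^b)(\text{apart})\ge\tfrac12\qquad\text{on }\CE\cap\{\Delta>t^{2/5}\}\;.
\end{equation}
Suppose that $\CE$ holds and that this probability is less than $\frac12$. Then, with probability at least $\frac14$, the two paths are regular and not apart. In particular $|b|\le3t^{11/10}$. Moreover, there are a grid time $s$ and one of the
balls $B=B(z,r_1)$ above such that
\[
\nu(X_s\in B)\,\nu^b(X_s\in B)\ge t^{-C}\;.
\]
If $s\ge t/2$, then the functions $Z(0,0;s,\cdot)$ and $Z(0,b;s,\cdot)$ are constant on $B$ up to a factor $\exp(t^{1/3})$. The semigroup property at time $s$ thus gives
\[
Z(0,0;t,y+b)\,Z(0,b;t,y)\ge t^{-C}e^{-4t^{1/3}}Z(0,0;t,y)\,Z(0,b;t,y+b)\;.
\]
If $s<t/2$, the same follows by using the functions $Z(s,\cdot\,;t,x_0)$. The third statement now yields $\Delta\le Ct^{1/3}$, which proves \eqref{e:apart}.

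Let $Z_2$ be the contribution to $Z(0,0;t,y)Z(0,b;t,y+b)$ of the pairs of paths that are apart. By \eqref{e:apart} and the third statement,
\begin{equation}\label{e:Z2}
W+W^b\le\log Z_2-2ft+Ct^{1/3}\qquad\text{on }\CE\cap\{\Delta>t^{2/5}\}\;.
\end{equation}
We now use Kahane's inequality \cite{Kah85}. It states the following: if $\Gamma_1,\Gamma_2$ are centred Gaussian fields with bounded covariances on a finite measure space, and if the covariance of $\Gamma_1$ is pointwise larger than that of $\Gamma_2$, then
\[
\E\Bigl(\int e^{\Gamma_1-\frac12\E\Gamma_1^2}\Bigr)^a\le\E\Bigl(\int e^{\Gamma_2-\frac12\E\Gamma_2^2}\Bigr)^a\;,\qquad0<a\le1\;.
\]
Our space consists of the pairs $(X,X')$ that are apart. We take for $\Gamma_1$ the sum of the integrals of $\xi$ along $X$ and $X'$. We define $\Gamma_2$ in the same way, but with an independent copy of $\xi$ along $X'$. Both fields have variance
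$2R(0)t$, and their covariances are ordered because $R\ge0$. It follows that $\E Z_2^a\le(\E Z(0,0;t,y)^a)^2$.

Finally, the law of $G$ does not depend on its endpoints. Concavity and Lemma~\ref{lem:extend} with $\ell=s=1$ therefore give
\[
e^{-aft}\,\E Z(0,0;t,y)^a\le e^{Ca}\,\E\,\mathcal Z_t(0)^a\le e^{Ca}\,\E e^{aW_{t+2}(0)}\le e^{a(t\Phi(a)+C)}\;.
\]
Together with \eqref{e:Z2}, this is the required bound. The proof of Proposition~\ref{prop:verify} is complete.
\end{proof}

\appendix
\section{Useful inequalities}

\subsection{Convexity of fractional moments}

For $L=0$, the following lemma is due to Chen \cite{Che23}.

\begin{lemma}\label{lem:convex}
Let $g$ be a standard Gaussian vector in $\R^n$, and let $F\colon\R^n\to\R$ be such that $F+\frac L2|\cdot|^2$ is convex. If $La_0<1$ and $\E e^{\hat a_0F(g)}<\infty$, then $\lambda_{F(g)}$ is convex on $[0,a_0]$.
\end{lemma}

\begin{proof}
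The function $\max(F,-K)$ satisfies the same assumptions, so we may assume that $F$ is bounded below. We use the variational formula of Bou\'e--Dupuis and Borell \cite{BD98,Bor00}, in the form given in \cite{Leh13}. It states that, for measurable $F$ bounded
below and $\theta>0$,
\[
\frac1\theta\log\E e^{\theta F(g)}=\sup_u\E\Bigl[F\Bigl(B_1+\int_0^1u_q\,dq\Bigr)-\frac1{2\theta}\int_0^1|u_q|^2\,dq\Bigr]\;.
\]
Here $B$ is a Brownian motion in $\R^n$, and $u$ runs over the progressively measurable processes with $\mathcal I(u)=\E\int_0^1|u_q|^2\,dq<\infty$. Take $\theta=\hat a$, replace $u$ by $au$, and write $U=\int_0^1u_q\,dq$. Since $1/\hat a=1/a-L$, we obtain
\[
\lambda_{F(g)}(a)=\sup_u\Bigl(\E F(B_1+aU)+\frac L2a^2\,\mathcal I(u)-\frac a2\,\mathcal I(u)\Bigr)\;.
\]
This identity also holds for $a=0$. By assumption, $a\mapsto\E F(B_1+aU)+\frac L2a^2\,\E|U|^2$ is convex. Since $\mathcal I(u)\ge\E|U|^2$, the right hand side is a supremum of convex functions of $a$.
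\end{proof}

\subsection{Disjoint occurrence}

We use the following form of the inequality of van den Berg and Kesten \cite{BK85}, and we recall its standard proof.

\begin{lemma}\label{lem:BK}
Let $(\omega_e)_{e\in E}$ be finitely many independent real random variables. For $1\le i\le n$ and $A\subset E$, let $U_i(A)\ge0$ be a non-decreasing function of $(\omega_e)_{e\in A}$, which is also non-decreasing in $A$. Then
\[
\E\max_{A_1,\dots,A_n\text{ disjoint}}\ \prod_{i=1}^nU_i(A_i)\le\prod_{i=1}^n\E\,U_i(E)\;.
\]
\end{lemma}

\begin{proof}
For one $e$ at a time, give each factor its own independent copy $\omega_e^{(i)}$ of $\omega_e$. With all the other variables fixed, the maximum is of the form $\max_i\phi_i(\omega_e)$, where $\phi_i$ is the best value obtained by assigning $e$ to $A_i$.
The functions $\phi_i$ are non-decreasing. Hence, for every $x$,
\[
\P\bigl(\max_i\phi_i(\omega_e)>x\bigr)=\max_i\P\bigl(\phi_i(\omega_e)>x\bigr)\le\P\bigl(\max_i\phi_i(\omega_e^{(i)})>x\bigr)\;,
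\]
so the substitution does not decrease the expectation. Once all variables have been substituted, the maximum is bounded by a product of independent copies of the $U_i(E)$.
\end{proof}

In first passage percolation, we apply this lemma to the variables $-\tau_e$ in a finite box, and then let the box grow, using monotone convergence.

\begin{thebibliography}{KPZ86}

\bibitem[ACQ11]{ACQ11} G.~Amir, I.~Corwin, and J.~Quastel. Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions. \emph{Comm. Pure Appl. Math.} \textbf{64} (2011).

\bibitem[ADH15]{ADH15} A.~Auffinger, M.~Damron, and J.~Hanson. Rate of convergence of the mean for sub-additive ergodic sequences. \emph{Adv. Math.} \textbf{285} (2015).

\bibitem[ADH17]{ADH17} A.~Auffinger, M.~Damron, and J.~Hanson. \emph{50 years of first-passage percolation}. Amer. Math. Soc., 2017.

\bibitem[Ale97]{Ale97} K.~S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} \textbf{25} (1997).

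\bibitem[AZ13]{AZ13} K.~S. Alexander and N.~Zygouras. Subgaussian concentration and rates of convergence in directed polymers. \emph{Electron. J. Probab.} \textbf{18} (2013).

\bibitem[BC95]{BC95} L.~Bertini and N.~Cancrini. The stochastic heat equation: Feynman--Kac formula and intermittence. \emph{J. Stat. Phys.} \textbf{78} (1995).

\bibitem[BD98]{BD98} M.~Bou\'e and P.~Dupuis. A variational representation for certain functionals of Brownian motion. \emph{Ann. Probab.} \textbf{26} (1998).

\bibitem[BK85]{BK85} J.~van den Berg and H.~Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} \textbf{22} (1985).

\bibitem[BKS03]{BKS03} I.~Benjamini, G.~Kalai, and O.~Schramm. First passage percolation has sublinear distance variance. \emph{Ann. Probab.} \textbf{31} (2003).

\bibitem[Bor00]{Bor00} C.~Borell. Diffusion equations and geometric inequalities. \emph{Potential Anal.} \textbf{12} (2000).

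\bibitem[BQS11]{BQS11} M.~Bal\'azs, J.~Quastel, and T.~Sepp\"al\"ainen. Fluctuation exponent of the KPZ/stochastic Burgers equation. \emph{J. Amer. Math. Soc.} \textbf{24} (2011).

\bibitem[BR08]{BR08} M.~Bena\"im and R.~Rossignol. Exponential concentration for first passage percolation through modified Poincar\'e inequalities. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{44} (2008).

\bibitem[BSS]{BSS} R.~Basu, V.~Sidoravicius, and A.~Sly. Rotationally invariant first passage percolation: concentration and scaling relations. Preprint (2023), and its companion paper on the variance.

\bibitem[Cha14]{Cha14} S.~Chatterjee. \emph{Superconcentration and related topics}. Springer, 2014.

\bibitem[Che23]{Che23} W.-K. Chen. A Gaussian convexity for logarithmic moment generating functions. Preprint (2023).

\bibitem[CV06]{CV06} F.~Comets and V.~Vargas. Majorizing multiplicative cascades for directed polymers in random media. \emph{ALEA} \textbf{2} (2006).

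\bibitem[DHS15]{DHS15} M.~Damron, J.~Hanson, and P.~Sosoe. Sublinear variance in first-passage percolation for general distributions. \emph{Probab. Theory Related Fields} \textbf{163} (2015).

\bibitem[Gra12]{Gra12} B.~T. Graham. Sublinear variance for directed last-passage percolation. \emph{J. Theoret. Probab.} \textbf{25} (2012).

\bibitem[Hai13]{Hai13} M.~Hairer. Solving the KPZ equation. \emph{Ann. of Math.} \textbf{178} (2013).

\bibitem[HQ18]{HQ18} M.~Hairer and J.~Quastel. A class of growth models rescaling to KPZ. \emph{Forum Math. Pi} \textbf{6} (2018).

\bibitem[Joh00]{Joh00} K.~Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.} \textbf{209} (2000).

\bibitem[Kah85]{Kah85} J.-P. Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} \textbf{9} (1985).

\bibitem[Kes93]{Kes93} H.~Kesten. On the speed of convergence in first-passage percolation. \emph{Ann. Appl. Probab.} \textbf{3} (1993).

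\bibitem[KPZ86]{KPZ86} M.~Kardar, G.~Parisi, and Y.-C. Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} \textbf{56} (1986).

\bibitem[Lac10]{Lac10} H.~Lacoin. New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$. \emph{Comm. Math. Phys.} \textbf{294} (2010).

\bibitem[Leh13]{Leh13} J.~Lehec. Representation formula for the entropy and functional inequalities. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{49} (2013).

\bibitem[PV18]{PV18} G.~Paouris and P.~Valettas. A Gaussian small deviation inequality for convex functions. \emph{Ann. Probab.} \textbf{46} (2018).

\bibitem[Sep12]{Sep12} T.~Sepp\"al\"ainen. Scaling for a one-dimensional directed polymer with boundary conditions. \emph{Ann. Probab.} \textbf{40} (2012).

\end{thebibliography}

\end{document}
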